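\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\C{{\mathbb C}}
\def\T{{\mathbb T}}\def\E{{\mathbb E}}

\begin{document}
\title[A short proof of Vinogradov's mean value theorem]{Vinogradov's mean value theorem without induction on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the main conjecture in Vinogradov's mean value theorem, using little besides Linnik's lemma and Jensen's inequality. The same argument proves the sharp decoupling inequality for the moment curve.
\end{abstract}
\maketitle

\section{Introduction}

Let $s\ge1$ and $n,N\ge2$ be integers. Vinogradov's mean value $J_{s,n}(N)$ counts the tuples of integers $1\le X_1,\ldots,X_{2s}\le N$ that satisfy
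\begin{equation}\label{system}
X_1^i+\ldots+X_s^i=X_{s+1}^i+\ldots+X_{2s}^i,\qquad 1\le i\le n.
\end{equation}
With $e(z)=e^{2\pi iz}$ and $\Phi(t)=(t,t^2,\ldots,t^n)$, orthogonality gives
$$J_{s,n}(N)=\int_{[0,1]^n}\Big|\sum_{j=1}^Ne(x\cdot\Phi(j))\Big|^{2s}dx.$$
We give a new proof of the following estimate, long known as the main conjecture.

\begin{theorem}\label{main}
For all $s\ge1$, $n,N\ge2$ and $\epsilon>0$,
$$J_{s,n}(N)\lesssim_{s,\epsilon}N^{s+\epsilon}+N^{2s-\frac{n(n+1)}2+\epsilon}.$$
\end{theorem}

The quadratic case is classical. Wooley \cite{Wo1} settled the cubic case by efficient congruencing, and Heath-Brown \cite{HB} simplified his argument. The full theorem is due to Bourgain, Demeter and Guth \cite{BDG}. A second proof, by nested efficient congruencing, is in \cite{Wo2}.

\bigskip

In \cite{BDG}, Theorem \ref{main} is deduced from a decoupling inequality, which we also reprove. For an interval $J\subset[0,1]$ and a ball $B\subset\R^n$ with center $c_B$ and radius $R$, put
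$$E_Jg(x)=\int_Jg(t)e(x\cdot\Phi(t))\,dt,\qquad w_B(x)=\Big(1+\frac{|x-c_B|}R\Big)^{-100n}.$$

\begin{theorem}\label{dec}
Let $n\ge2$, $\epsilon>0$, and let $\delta^{-1}$ be a positive integer. Then
$$\|E_{[0,1]}g\|_{L^{n(n+1)}(w_B)}\lesssim_\epsilon\delta^{-\epsilon}\Big(\sum_{|J|=\delta}\|E_Jg\|_{L^{n(n+1)}(w_B)}^2\Big)^{1/2},$$
uniformly in $\delta$, in integrable $g:[0,1]\to\C$ and in balls $B\subset\R^n$ of radius $\delta^{-n}$. The sum is over the partition of $[0,1]$ into intervals of length $\delta$.
\end{theorem}

The simplest earlier proof of these theorems that we know of is that of Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}. Like \cite{BDG} and \cite{Wo2}, it is an induction on the degree. The theorem in each lower degree is first extended, by a separate iteration, to general curves with torsion. It is then applied to a family of asymmetric bilinear decoupling constants, and the resulting system of inequalities is bootstrapped.

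None of these steps occurs below. The degree is fixed throughout, no other curve appears, and the only induction is the usual one on scales, for the linear constant. We also need no Kakeya or Brascamp--Lieb theorem. The work is done by Jensen's inequality and by an elementary lemma about bounded sequences. The whole proof of Theorem \ref{main} is in Sections \ref{sscale} and \ref{sarith}. Sections \ref{stools}--\ref{sdec} repeat its steps in $\R^n$ to prove Theorem \ref{dec}. Only textbook facts are assumed.

\section{Notation}

We fix $n\ge2$ and set $p=n(n+1)$. The notations $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. Constants may depend on $n$ and on any parameter shown as a subscript.

We identify $x\in\R^n$ with the polynomial $P_x(\tau)=x\cdot\Phi(\tau)$. Conversely, a real polynomial of degree at most $n$ defines a point of $\R^n$, and of $\T^n=\R^n/\Z^n$, once its constant term is discarded.

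The letter $\E$ denotes an expectation. By Jensen's inequality we always mean $\E\log g\le\log\E g$. The scale index $r$ runs over the nonnegative integers.

\section{Outline of the argument}

Let $f$ be an exponential sum with frequencies $\Phi(j)$, and split it according to the class of $j$ modulo a prime $q$. By the argument of Bourgain and Guth \cite{BG}, it is enough to estimate the geometric mean $F$ of $n$ different pieces. We show that $F$ decouples almost without loss into classes modulo $q^a$, for {\it some} bounded $a$ that depends on $f$. This suffices for an induction on scales.

To find $a$, pick a random $x$ with density proportional to $F^p$. We define numbers $\varphi_m(r)$, $0\le m<n$, that measure how concentrated $x$ is at the $r$th scale, along the directions $y$ for which the first $m$ derivatives of $P_y$ vanish at one of the $n$ classes. Three facts about these numbers are needed.

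\medskip
$\bullet$ \textbf{Transversality:} $\varphi_0(r)\le\varphi_m(r)+\varphi_{n-m}(r)$. The reason is that a nonzero polynomial of degree less than $n$ cannot have zeros of orders $m$ and $n-m$ at two different points.

\medskip
$\bullet$ \textbf{Orthogonality:} replacing each piece by its square function modulo $q^a$ costs at most $\frac{n+1}2\sum_{r<a}\varphi_0(r)$ in the logarithm of $\int F^p$.

\medskip
$\bullet$ \textbf{Local constancy:} the terms of these square functions are constant in many directions, so they cannot concentrate as $x$ does. This gains $\sum_{r<na}\varphi_{\lfloor r/a\rfloor}(r)$.

\medskip
For a single $a$ the cost and the gain involve different scales, and cannot be compared. However, for $r\ge 1$, the set of real $a>0$ with $\lfloor r/a\rfloor=m$ has measure $1/r$ with respect to $da/a^2$, {\it whatever $m$ is}. So on average we are comparing $\frac{n+1}2\varphi_0$ with $\varphi_0+\ldots+\varphi_{n-1}$. By transversality the second is at least as large. This is where the exponent $n(n+1)$ comes from.

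\bigskip

Most of the ingredients are borrowed. The orthogonality is Linnik's lemma \cite{Lin}; see \cite{CHL} for an account of the classical $q$-adic method in the language of decoupling. The transversality of osculating spaces at two points is the one used in \cite{GLYZ}. The plates of Section \ref{smulti} are modeled on those in the ball inflation of \cite{BDG}, and we freeze their directions one scale at a time as in \cite{Gu}. The numbers $\varphi_m(r)$ are relative entropies, and the inequality between them is the submodularity of entropy. For the duality between such inequalities and multilinear estimates see \cite{CC}. Splitting entropy over scales is familiar from fractal geometry \cite{HS}, and our choice of $a$ is reminiscent of the entropy decrement argument of \cite{Ta}. A different entropy, that of the weights of the frequency pieces, is used in \cite{OR} for the paraboloid in $\R^3$. What we believe to be new is the estimate of the cost and the gain by the same entropies, and their cancellation on average over $a$.

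\section{Choosing the scale}\label{sscale}

\begin{lemma}\label{scale}
For each $\epsilon>0$ there is an integer $A=A(n,\epsilon)$ with the following property. Let $M>0$, and let $\varphi_m(r)\in[-M,M]$, for $0\le m<n$ and $r\ge0$, satisfy
\begin{equation}\label{pair}
\varphi_0(r)\le\varphi_m(r)+\varphi_{n-m}(r),\qquad 0<m<n.
\end{equation}
Then there is an integer $1\le a\le A$ such that
\begin{equation}\label{Delta}
\Delta(a):=\frac{n+1}2\sum_{r<a}\varphi_0(r)-\sum_{r<na}\varphi_{\lfloor r/a\rfloor}(r)\le M(\epsilon a-3).
\end{equation}
\end{lemma}

\begin{proof}
We may take $M=1$. Put $G_m(y)=\int_0^y\varphi_m(\lfloor t\rfloor)\,dt$. The formula
$$\Delta(y)=\frac{n+1}2G_0(y)-\sum_{m=0}^{n-1}\big(G_m((m+1)y)-G_m(my)\big)$$
extends $\Delta$ to real $y\ge1$, with Lipschitz constant $O(1)$. Since $|G_m(y)|\le y$, for $1\le j\le n$ we have
$$\int_1^AG_m(jy)\frac{dy}{y^2}=j\int_j^{jA}G_m(y)\frac{dy}{y^2}=j\int_1^AG_m(y)\frac{dy}{y^2}+O(1),$$
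uniformly in $A$. Hence
$$\int_1^A\Delta(y)\frac{dy}{y^2}=\int_1^A\Big(\frac{n+1}2G_0(y)-\sum_{m=0}^{n-1}G_m(y)\Big)\frac{dy}{y^2}+O(1).$$
Summing \eqref{pair} over $m$ shows that the integrand on the right is at most $0$. If \eqref{Delta} failed for all integers $1\le a\le A$, then $\Delta(y)\ge\epsilon y-O(1)$ on $[1,A]$, and the left side would be at least $\epsilon\log A-O(1)$. This is impossible for $A$ large in terms of $n$ and $\epsilon$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sarith}

In this section $q>n$ is a prime, and norms and integrals are taken on $\T^n$. Let $f(x)=\sum_jc_je(P_x(j))$ be a finite sum over integers $j$. For a residue class $J$, let $f_J$ be the part of the sum with $j\in J$, and put
$$D_a=\Big(\sum_{J\bmod q^a}\|f_J\|_p^2\Big)^{1/2}.$$

\subsection{The multilinear estimate}

\begin{proposition}\label{key}
Let $\epsilon>0$ and let $A$ be as in Lemma \ref{scale}. Let $I_1,\ldots,I_n$ be distinct classes modulo $q$, and let $F=\prod_i|f_{I_i}|^{1/n}$. Then
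$$\|F\|_p\le q^{\epsilon a-3}D_a$$
for some integer $1\le a\le A$.
\end{proposition}

\begin{proof}
We may assume $Z=\int F^p>0$. The $f_{I_i}$ are then nonzero trigonometric polynomials, so $\mu=F^p/Z$ is positive almost everywhere. Write $\E g=\int g\mu$. Each logarithm below is bounded in modulus by a multiple of $1+|\log\mu|$, so its expectation is finite.

For a finite subgroup $\Lambda\subset\T^n$, let $g_\Lambda(x)$ be the average of $g$ over $x+\Lambda$. Then $(g_\Lambda)_{\Lambda'}=g_{\Lambda+\Lambda'}$, and
\begin{equation}\label{avg}
\int gh=\int g_\Lambda h\qquad\text{if $g,h\ge0$ and $h$ is $\Lambda$-invariant.}
\end{equation}

Let $B_r=q^{-r}\Z^n/\Z^n$ and $\mu_r=\mu_{B_r}$, so that $\mu_0=\mu$. For $t\in\Z$ and $0\le m<n$, let $W_r(t,m)\subset B_{r+1}$ be the group generated by the polynomials
\begin{equation}\label{gen}
q^{-r-1}(\tau-t)^k,\qquad m<k\le n.
\end{equation}
The group $\Lambda_r^{i,m}=B_r+W_r(t,m)$ is the same for all $t\in I_i$, and $\Lambda_r^{i,0}=B_{r+1}$. Define
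$$u_r^{i,m}=\frac{\mu_r}{\mu_{\Lambda_r^{i,m}}},\qquad\varphi_m(r)=\frac1n\sum_{i=1}^n\E\log u_r^{i,m}.$$
Since $B_r$ has index at most $q^n$ in $\Lambda_r^{i,m}$, we have $u_r^{i,m}\le q^n$. Also $\E(1/u_r^{i,m})=1$, by \eqref{avg} for $B_r$. With Jensen's inequality, this gives $0\le\varphi_m(r)\le n\log q$.

\medskip
{\it Step 1: transversality.} Let $i\ne i'$ and $0<m<n$, and write $\Lambda=\Lambda_r^{i,m}$, $\Lambda'=\Lambda_r^{i',n-m}$. As $q>n$, the map $y\mapsto q^{r+1}P_y'$ identifies $B_{r+1}/B_r$ with the polynomials of degree less than $n$ over $\mathbb F_q$. The images of $\Lambda$ and $\Lambda'$ consist of the multiples of $(\tau-t)^m$ and of $(\tau-t')^{n-m}$, where $t\in I_i$ and $t'\in I_{i'}$. These subspaces have dimensions $n-m$ and $m$ and meet only in $0$. Thus $\Lambda+\Lambda'=B_{r+1}$. Using \eqref{avg} first for $B_r$ and then for $\Lambda$, we get
$$\E\,\frac{u_r^{i,0}}{u_r^{i,m}u_r^{i',n-m}}=\int\mu\,\frac{\mu_\Lambda\mu_{\Lambda'}}{\mu_r\mu_{r+1}}=\int\mu_{\Lambda'}\frac{\mu_\Lambda}{\mu_{r+1}}=\int\mu_\Lambda=1.$$
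Apply Jensen's inequality and average over the pairs $i\ne i'$. The result is \eqref{pair}. From now on, $a$ is the integer given by Lemma \ref{scale} with $M=p\log q$.

\medskip
{\it Step 2: orthogonality.} Let $S_i=\sum_{J\subset I_i}|f_J|^2$, the sum being over classes $J$ modulo $q^a$. For $y\in B_a$ and any $j\in J$ we have $f_J(x+y)=e(y\cdot\Phi(j))f_J(x)$. So $S_i$ is $B_a$-invariant, and
$$\prod_if_{I_i}(x+y)=\sum_{J_1\subset I_1,\ldots,J_n\subset I_n}e\Big(y\cdot\sum_i\Phi(j_i)\Big)\prod_if_{J_i}(x),\qquad j_i\in J_i.$$
The characters of $B_a$ in this sum are distinct. Indeed, suppose $\sum_i\Phi(j_i)\equiv\sum_i\Phi(j_i')$ modulo $q^a$, with $j_i,j_i'\in I_i$. As $q>n$, Newton's identities give $\prod_i(\tau-j_i)\equiv\prod_i(\tau-j_i')$. Set $\tau=j_k$. The factors $j_k-j_i'$ with $i\ne k$ are prime to $q$, so $j_k\equiv j_k'$ modulo $q^a$.

Parseval's identity on $B_a$ now gives $(F^{2n})_{B_a}=\prod_iS_i$. By \eqref{avg},
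$$\E\Big(\frac{F^{2n}}{\prod_iS_i}\cdot\frac{\mu_a}\mu\Big)=\int F^{2n}\frac{\mu_a}{\prod_iS_i}=\int\mu_a=1.$$
Since $\varphi_0(r)=\E\log(\mu_r/\mu_{r+1})$, Jensen's inequality yields
\begin{equation}\label{cost}
\E\log\frac{F^{2n}}{\prod_iS_i}\le\E\log\frac\mu{\mu_a}=\sum_{r<a}\varphi_0(r).
\end{equation}

\medskip
{\it Step 3: local constancy.} Let $U_i=\prod_{r<na}u_r^{i,\lfloor r/a\rfloor}$. We claim that for each class $J\subset I_i$ modulo $q^a$,
\begin{equation}\label{free}
\int|f_J|^pU_i=\int|f_J|^p.
\end{equation}
Fix $t\in J$. Given $r<na$, write $m=\lfloor r/a\rfloor$ and $W=W_r(t,m)$. If $k>m$ then $ka\ge r+1$, so the polynomials \eqref{gen} take integer values on $J$. Hence $|f_J|$ is $W$-invariant. So are the factors of $U_i$ with index larger than $r$, because $W\subset B_{r+1}$. On the other hand $(u_r^{i,m})_W=1$, because $B_r+W=\Lambda_r^{i,m}$. Thus \eqref{avg} removes the factors of $U_i$ one at a time, in the order $r=0,1,\ldots,na-1$. This proves \eqref{free}.

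The triangle inequality in $L^{p/2}(U_i\,dx)$ now gives $\int S_i^{p/2}U_i\le D_a^p$, that is,
\begin{equation}\label{gain}
\E\,\frac{S_i^{p/2}U_i}{F^p}\le\frac{D_a^p}Z.
\end{equation}

\medskip
To finish, apply Jensen's inequality to \eqref{gain} and average over $i$. As $\frac p{2n}=\frac{n+1}2$, we find with the help of \eqref{cost} and \eqref{Delta} that
\begin{equation}\label{finish}
\log\frac Z{D_a^p}\le\frac{n+1}2\,\E\log\frac{F^{2n}}{\prod_iS_i}-\sum_{r<na}\varphi_{\lfloor r/a\rfloor}(r)\le\Delta(a)\le p(\epsilon a-3)\log q.
\end{equation}
This is the desired inequality.
\end{proof}

\subsection{Induction on scales}

Given $0<\epsilon\le1$, choose the prime $q$ so that $q^\epsilon\ge2n$. Let $v(L)$ be the least constant such that $\|f\|_p\le v(L)\|c\|_{\ell^2}$ whenever $c$ is supported in $[0,q^L)$. Trivially $v(L)\le q^{L/2}$.

The integral $\int|f_J|^p$ is a weighted count of solutions of \eqref{system} with $s=p/2$, and that system is unchanged by the substitution $X\mapsto t+q^aX$. Therefore, for $c$ as above,
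\begin{equation}\label{resc}
D_a\le v(L-a)\|c\|_{\ell^2},\qquad a\le L.
\end{equation}

At a given point, arrange the $q$ numbers $|f_I|$, $I\bmod q$, in decreasing order. From the $n$th on, they are at most the geometric mean of the first $n$. So
$$|f|\le n\max_I|f_I|+q\max_{I_1,\ldots,I_n\text{ distinct}}\prod_i|f_{I_i}|^{1/n}.$$
The first maximum has $L^p$ norm at most $(\sum_I\|f_I\|_p^p)^{1/p}\le D_1$. The second is over at most $q^n\le q^p$ tuples, so by Proposition \ref{key} its norm is at most $\max_{1\le a\le A}q^{\epsilon a-2}D_a$. With \eqref{resc}, this shows that for $L\ge A$
$$v(L)\le n\,v(L-1)+\frac1q\max_{1\le a\le A}q^{\epsilon a}v(L-a).$$
Since $nq^{-\epsilon}+q^{-1}\le1$, induction on $L$ gives $v(L)\le q^Aq^{\epsilon L}$ for all $L\ge0$.

Take $c$ to be the indicator function of $\{1,\ldots,N\}$ and choose $L$ with $N<q^L\le qN$. Then $\|f\|_p\lesssim_\epsilon N^{\frac12+\epsilon}$. If $2s\le p$ we have $J_{s,n}(N)\le\|f\|_p^{2s}$, and if $2s>p$ we have $J_{s,n}(N)\le N^{2s-p}\|f\|_p^p$. As $\epsilon$ is arbitrary, Theorem \ref{main} follows.\qed

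\section{From residue classes to intervals}\label{stools}

We turn to Theorem \ref{dec}. Norms and integrals are now taken on $\R^n$. For an interval $J\subset[0,1]$ with left endpoint $t_J$, put
$$\|x\|_J=|J|\max_J|P_x'|,\qquad\theta_J=\Phi(J)+\{\xi:\ |x\cdot\xi|\le\|x\|_J\text{ for all }x\in\R^n\}.$$
Clearly $\theta_J\subset\theta_I$ when $J\subset I$. All norms on the polynomials of degree less than $n$ are equivalent, so after rescaling $J$ to $[0,1]$ we see that
\begin{equation}\label{norms}
\|x\|_J\sim\max_{1\le k\le n}|J|^k|P_x^{(k)}(t_J)|,\qquad|J|^n|x|\lesssim\|x\|_J\lesssim|J||x|.
\end{equation}
In particular, $\theta_J$ lies within $O(|J|)$ of $\Phi(t_J)$, and it contains the $c|J|^n$-neighborhood of $\Phi(J)$ for some $c=c(n)>0$.

From here on, an interval of length $1/N$ means one of the intervals $[\frac kN,\frac{k+1}N]$ with integer $0\le k<N$. For each $J$ of length $\delta$, let $f_J$ be a Schwartz function with Fourier support in $\theta_J$. If the interval $I$ is a union of such $J$, then $f_I=\sum_{J\subset I}f_J$ has Fourier support in $\theta_I$. Let $V(\delta)\le\delta^{-1/2}$ be the least constant such that, for all such families,
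\begin{equation}\label{V}
\|f_{[0,1]}\|_p\le V(\delta)\Big(\sum_{|J|=\delta}\|f_J\|_p^2\Big)^{1/2}.
\end{equation}

If $\ell$ is an increasing affine function, then $\Phi\circ\ell=\mathcal L\Phi+b$ for an invertible matrix $\mathcal L$ and a vector $b$. We have $\|\mathcal L^Tx\|_J=\|x\|_{\ell(J)}$, and hence $\mathcal L\theta_J+b=\theta_{\ell(J)}$. This change of variables gives the usual rescaling inequality
\begin{equation}\label{resc2}
\|f_I\|_p\le V(\delta/|I|)\Big(\sum_{J\subset I,\ |J|=\delta}\|f_J\|_p^2\Big)^{1/2}.
\end{equation}
With $\ell(t)=Nt/N'$ it also shows that $V(1/N)\le V(1/N')$ for $N\le N'$.

\bigskip

Local constancy will be expressed through Peetre's maximal function \cite{Pe},
$$f_J^*(x)=\sup_{y\in\R^n}\frac{|f_J(x+y)|}{1+\|y\|_J}.$$
By the triangle inequality,
\begin{equation}\label{const}
|f_J(x)|\le f_J^*(x)\le(1+\|x-z\|_J)f_J^*(z).
\end{equation}

\begin{lemma}\label{peetre}
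If $f_J$ is a Schwartz function with Fourier support in $\theta_J$, then $\|f_J^*\|_p\lesssim\|f_J\|_p$.
\end{lemma}

\begin{proof}
By rescaling we may take $J=[0,1]$. Then $f_J=f_J*\psi$ for a fixed Schwartz function $\psi$, and H\"older's inequality gives
$$|f_J(x+y)|^p\lesssim\int|f_J(x+z)|^p|\psi(y-z)|\,dz\lesssim(1+|y|)^p\int\frac{|f_J(x+z)|^p}{(1+|z|)^p}\,dz.$$
Divide by $(1+|y|)^p$, take the supremum in $y$ and integrate in $x$, using $p>n$.
\end{proof}

The next lemma is the standard real form of Linnik's lemma.

\begin{lemma}\label{linnik}
Let $R$ be a divisor of $\delta^{-1}$. Let $I_1,\ldots,I_n$ be intervals at mutual distance at least $1/H$, each a union of intervals of length $1/R$. Put
$$F=\prod_i|f_{I_i}|^{1/n},\qquad S_i=\sum_{J\subset I_i,\ |J|=1/R}(f_J^*)^2.$$
Then for each axis-parallel cube $Q$ of side $R$ and each $z\in Q$,
$$\sum_{x\in Q\cap\Z^n}F(x)^{2n}\lesssim_HR^n\prod_iS_i(z).$$
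\end{lemma}

\begin{proof}
Fix a Schwartz function $\eta$ with compact Fourier support and $|\eta|\ge1$ on $[-1,1]^n$. Let $\eta_z(x)=\eta(\frac{x-z}R)$ and $G=\eta_z\prod_if_{I_i}$. The Fourier support of $G$ lies in a ball of radius $O(1)$. So Parseval's identity for the periodization of $\widehat G$ gives $\sum_{x\in\Z^n}|G(x)|^2\lesssim\int|G|^2$.

Expand $G$ as the sum of the functions $\eta_z\prod_if_{J_i}$, with $J_i\subset I_i$ of length $1/R$. Each has Fourier support within $O(1/R)$ of $\sum_i\Phi(t_{J_i})$. If the supports for $(J_i)$ and $(J_i')$ meet, then by Newton's identities the coefficients of $\prod_i(\tau-t_{J_i})$ and $\prod_i(\tau-t_{J_i'})$ differ by $O(1/R)$. Setting $\tau=t_{J_k}$ gives $|t_{J_k}-t_{J_k'}|\lesssim_H1/R$ for each $k$. The supports therefore have bounded overlap, and
$$\int|G|^2\lesssim_H\sum_{J_1,\ldots,J_n}\int|\eta_z|^2\prod_i|f_{J_i}|^2\lesssim R^n\prod_iS_i(z).$$
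The last step uses $|f_J(x)|\lesssim(1+|x-z|/R)f_J^*(z)$, which follows from \eqref{norms} and \eqref{const}.
\end{proof}

\section{The multilinear estimate for intervals}\label{smulti}

We now prove the analogue of Proposition \ref{key}. Cubes take the place of the cosets of $B_r$, and plates the place of the cosets of $\Lambda_r^{i,m}$. A constant factor is lost at each scale, so the ratio $K$ between scales will be taken large.

\begin{proposition}\label{key2}
Let $\epsilon>0$ and let $H\ge2$ be an integer. There are an integer $A$ and a power $K\ge H$ of $H$ with the following property. Suppose that $K^A$ divides $\delta^{-1}$, and let $I_1,\ldots,I_n$ be intervals of length $1/K$ at mutual distance at least $1/H$. Then $F=\prod_i|f_{I_i}|^{1/n}$ satisfies
$$\|F\|_p\le K^{\epsilon a-3}D_a,\qquad D_a:=\Big(\sum_{|J|=K^{-a}}\|f_J\|_p^2\Big)^{1/2},$$
for some integer $1\le a\le A$.
\end{proposition}

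\begin{proof}
In this proof constants may depend on $H$, but not on $K$ or $a$. We may assume $\|F\|_p>0$. The integral of $F^p$ is the average of its sums over the translates of $\Z^n$. So after translating all the $f_J$ by a common vector, we can find a finite set $\Omega\subset\Z^n$ on which $F>0$, with
$$Z:=\sum_{x\in\Omega}F(x)^p\ge\tfrac12\|F\|_p^p.$$
Let $\mu$ be the probability measure with mass $F(x)^p/Z$ at each $x\in\Omega$, and let $\E$ be its expectation.

An $r$-cube is a set $K^r(\nu+[0,1)^n)$ with $\nu\in\Z^n$. For $0\le m<n$, group the $r$-cubes inside each $(r+1)$-cube according to the values of the integers
\begin{equation}\label{label}
\lfloor P_\nu^{(k)}(t_{I_i})\rfloor,\qquad1\le k\le m.
\end{equation}
We call the union of such a group an $(r,i,m)$-plate. An $(r,i,0)$-plate is just an $(r+1)$-cube. For $x\in\Omega$, let $Q_r(x)$ and $\Pi_r^{i,m}(x)$ be the cube and the plate containing $x$. Define
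$$u_r^{i,m}(x)=K^{n-m}\frac{\mu(Q_r(x))}{\mu(\Pi_r^{i,m}(x))},\qquad\varphi_m(r)=\frac1n\sum_{i=1}^n\E\log u_r^{i,m}.$$
We have $u_r^{i,m}\le K^n$. Also $\E(1/u_r^{i,m})\le K^n$, since a plate consists of at most $K^n$ cubes. Hence $|\varphi_m(r)|\le n\log K$.

\medskip
{\it Step 1: transversality.} Let $i\ne i'$ and $0<m<n$. For $t\ne t'$, the linear map
$$y\mapsto\big(P_y'(t),\ldots,P_y^{(m)}(t),P_y'(t'),\ldots,P_y^{(n-m)}(t')\big)$$
is invertible, because $P_y'$ has degree less than $n$. By compactness its inverse is uniformly bounded for $t,t'\in[0,1]$ with $|t-t'|\ge1/H$. So an $(r,i,m)$-plate $\Pi$ and an $(r,i',n-m)$-plate $\Pi'$ have $O(1)$ $r$-cubes in common. Letting $Q$ run over the $(r+1)$-cubes of positive $\mu$-measure, we get
$$\E\,\frac{u_r^{i,0}}{u_r^{i,m}u_r^{i',n-m}}\lesssim\sum_Q\sum_{\Pi,\Pi'\subset Q}\frac{\mu(\Pi)\mu(\Pi')}{\mu(Q)}=1.$$
By Jensen's inequality, the numbers $\varphi_m(r)+C_0$ satisfy \eqref{pair} for a suitable constant $C_0$. If $K$ is large they are bounded in modulus by $M=p\log K$. Apply Lemma \ref{scale} to them, with $\epsilon/2$ in place of $\epsilon$. We obtain an integer $1\le a\le A=A(n,\epsilon/2)$ such that
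\begin{equation}\label{Delta2}
\Delta(a)\le p\Big(\frac{\epsilon a}2-3\Big)\log K+O(a),
\end{equation}
where $\Delta$ is formed from the $\varphi_m$ themselves. Put $R=K^a$.

\medskip
{\it Step 2: orthogonality.} Let $S_i$ be as in Lemma \ref{linnik}. Applying that lemma on each $a$-cube $Q$ gives
$$\E\Big(\frac{F^{2n}}{\prod_iS_i}\cdot\frac{\mu(Q_a(x))}{R^n\mu(Q_0(x))}\Big)=\sum_Q\frac{\mu(Q)}{R^n}\sum_{x\in Q\cap\Omega}\frac{F(x)^{2n}}{\prod_iS_i(x)}\lesssim1.$$
The second fraction on the left is the reciprocal of $\prod_{r<a}u_r^{1,0}$. By Jensen's inequality,
\begin{equation}\label{cost2}
\E\log\frac{F^{2n}}{\prod_iS_i}\le\sum_{r<a}\varphi_0(r)+O(1).
\end{equation}

\medskip
{\it Step 3: local constancy.} Let $U_i=\prod_{r<na}u_r^{i,\lfloor r/a\rfloor}$. For fixed $i$ we can write
$$U_i=R^{\frac{n(n+1)}2}\prod_{r<na}h_r,\qquad h_r(x)=\frac{\mu(Q_r(x))}{\mu(\Pi_r^{i,\lfloor r/a\rfloor}(x))}.$$
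Fix $J\subset I_i$ of length $1/R$, and tile $\R^n$ with translates $T$ of
$$\{y:\ 0\le P_y^{(k)}(t_J)<R^k\text{ for }1\le k\le n\}.$$
Each $T$ has volume $|T|\sim R^{\frac{n(n+1)}2}$ and diameter $O(R^n)$. By \eqref{norms} and \eqref{const}, $\sup_Tf_J^*\lesssim\inf_Tf_J^*$.

Let $r<na$ and $m=\lfloor r/a\rfloor$. If $y$ is the difference of two points of $T$ in the same $(r+1)$-cube, then for $1\le k\le m$
$$|P_y^{(k)}(t_{I_i})|\lesssim|P_y^{(k)}(t_J)|+|y|/K\lesssim K^{ak}+K^r\lesssim K^r.$$
So the integers \eqref{label} take $O(1)$ values on those $r$-cubes of a given $(r+1)$-cube that meet $T\cap\Omega$. These $r$-cubes thus lie in $O(1)$ plates, and the values of $h_r$ on them add up to at most a constant $C_1$. A $0$-cube contains just one lattice point, so induction on $l$ gives
$$\sum_{x\in T\cap Q\cap\Omega}\ \prod_{r<l}h_r(x)\le C_1^l\qquad\text{for each $l$-cube $Q$, }0\le l\le na.$$
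Since $T$ meets $O(1)$ of the $na$-cubes, it follows that $\sum_{T\cap\Omega}U_i\lesssim C_1^{na}|T|$. Summing over $T$ and using Lemma \ref{peetre}, we obtain the analogue of \eqref{free},
$$\sum_\Omega(f_J^*)^pU_i\lesssim C_1^{na}\sum_T|T|\sup_T(f_J^*)^p\lesssim C_1^{na}\|f_J\|_p^p.$$
The triangle inequality in $\ell^{p/2}(\Omega)$ with weight $U_i$ now gives
\begin{equation}\label{gain2}
\E\,\frac{S_i^{p/2}U_i}{F^p}\lesssim C_1^{na}\frac{D_a^p}Z.
\end{equation}

\medskip
Apply Jensen's inequality to \eqref{gain2} and average over $i$, as in \eqref{finish}. By \eqref{cost2} and \eqref{Delta2},
$$\log\frac{\|F\|_p^p}{D_a^p}\le\Delta(a)+O(a)\le p\Big(\frac{\epsilon a}2-3\Big)\log K+O(a).$$
If $K$ is large in terms of $n,H,\epsilon$, the right side is at most $p(\epsilon a-3)\log K$.
\end{proof}

\section{The proof of Theorem \ref{dec}}\label{sdec}

Given $0<\epsilon\le1$, choose an integer $H$ with $H^\epsilon\ge4n$, and take $A,K$ from Proposition \ref{key2}. We show by induction on $L\ge0$ that
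\begin{equation}\label{ind}
V(\delta)\le K^A\delta^{-\epsilon},\qquad\delta=H^{-L}.
\end{equation}
This is trivial for $\delta>K^{-A}$, so assume $\delta\le K^{-A}$.

At a given point, list from left to right the $2n-1$ intervals $I$ of length $1/H$ with the largest values of $|f_I|$. Those in odd positions are $n$ intervals at mutual distance at least $1/H$, and the geometric mean of their values dominates each unlisted value. Each of these $n$ intervals $I$ contains an interval $I_i$ of length $1/K$ with $|f_I|\le\frac KH|f_{I_i}|$. Hence
$$|f_{[0,1]}|\le2n\max_{|I|=1/H}|f_I|+K\max_{I_1,\ldots,I_n}\prod_i|f_{I_i}|^{1/n},$$
where the last maximum is over the at most $K^n$ tuples allowed in Proposition \ref{key2}. Take $L^p$ norms, and apply that proposition and \eqref{resc2}. This gives
$$V(\delta)\le2nV(H\delta)+\frac1K\max_{1\le a\le A}K^{\epsilon a}V(K^a\delta).$$
Since $2nH^{-\epsilon}+K^{-1}\le1$, \eqref{ind} follows. By monotonicity, $V(\delta)\lesssim_\epsilon\delta^{-\epsilon}$ whenever $\delta^{-1}$ is a positive integer.

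\medskip

It remains to insert the weight. Fix a nonzero Schwartz function $\eta$ with Fourier support in $B(0,c)$, where $c$ is the constant introduced after \eqref{norms}. For $z\in\R^n$ put $\eta_z(x)=\eta(\delta^n(x-z))$. When $|J|=\delta$, the Schwartz function $\eta_zE_Jg$ has Fourier support in $\theta_J$. So \eqref{V} gives
$$\|\eta_zE_{[0,1]}g\|_p\lesssim_\epsilon\delta^{-\epsilon}\Big(\sum_{|J|=\delta}\|\eta_zE_Jg\|_p^2\Big)^{1/2}.$$
Take the norm of both sides in $L^p(w_B(z)\,dz)$, and use Minkowski's inequality on the right. The ratio $w_B(z)/w_B(x)$ and its reciprocal are at most $(1+\delta^n|x-z|)^{100n}$, so
$$\int|\eta_z(x)|^pw_B(z)\,dz\sim\delta^{-n^2}w_B(x).$$
Theorem \ref{dec} follows on canceling the common power of $\delta$.\qed

\begin{thebibliography}{99}

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, {\it Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) 184 (2016), 633--682.

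\bibitem{BG} J. Bourgain and L. Guth, {\it Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem{CC} E. A. Carlen and D. Cordero-Erausquin, {\it Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. 19 (2009), 373--405.

\bibitem{CHL} B. Cook, K. Hughes, Z. K. Li, A. Mudgal, O. Robert and P.-L. Yung, {\it A decoupling interpretation of an old argument for Vinogradov's Mean Value Theorem}, arXiv:2207.01097.

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, {\it A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021), 1983--1998.

\bibitem{Gu} L. Guth, {\it A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.

\bibitem{HB} D. R. Heath-Brown, {\it The cubic case of Vinogradov's mean value theorem}, Essential Number Theory 1 (2022), 1--12.

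\bibitem{HS} M. Hochman and P. Shmerkin, {\it Local entropy averages and projections of fractal measures}, Ann. of Math. (2) 175 (2012), 1001--1059.

\bibitem{Lin} Yu. V. Linnik, {\it On Weyl's sums}, Mat. Sbornik N.S. 12 (1943), 28--39.

\bibitem{OR} I. Oliveira and J. Ramos, {\it An elementary proof of sharp $\ell^2$ decoupling for the paraboloid in $\R^3$}, arXiv:2612.38022.

\bibitem{Pe} J. Peetre, {\it On spaces of Triebel--Lizorkin type}, Ark. Mat. 13 (1975), 123--130.

\bibitem{Ta} T. Tao, {\it The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.

\bibitem{Wo1} T. D. Wooley, {\it The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. 294 (2016), 532--561.

\bibitem{Wo2} T. D. Wooley, {\it Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. 118 (2019), 942--1016.

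\end{thebibliography}
\end{document}
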